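# Global existence and convergence for fluid vesicles in three-dimensional Stokes flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a closed, locally inextensible fluid membrane with Canham–Helfrich bending energy, immersed in a Stokes fluid filling $\mathbb R^3$. Without surface viscosity, we prove that every solution exists for all time and converges to an equilibrium, unless two sheets come together or a handle collapses. In particular, for zero spontaneous curvature, every embedded sphere with Willmore energy below $8\pi$ stays smooth and embedded and converges. This last conclusion also holds for small surface viscosity. For arbitrary surface viscosity we construct, from the same data, a global embedded solution that converges and is smooth outside a compact set of times of dimension at most $1/3$.

## 1. Introduction

### The model

A *surface* is a smooth, closed, connected, embedded surface $\Gamma=\partial E\subset\mathbb R^3$, with $E$ bounded. Let $\nu$ be its outer normal, $P$ the tangential projection, $A=-\nabla_\Gamma\nu$ and $H=\operatorname{tr}A$. For $C_0\in\mathbb R$ put
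$$F=\tfrac12\int_\Gamma(H-C_0)^2,\qquad W=\tfrac14\int_\Gamma H^2 .$$
The first variation is $\delta F(\phi)=\int_\Gamma G\,\phi\cdot\nu$, where
$$G=\Delta_\Gamma H+(H-C_0)|A|^2-\tfrac12H(H-C_0)^2 .$$
A *Helfrich surface* is a solution of $G=p_0-q_0H$ with constants $p_0,q_0$.

Write $e(u)$ for the symmetric gradient, $e_\Gamma(u)=Pe(u)P$ and $\operatorname{Div}u=\operatorname{tr}e_\Gamma(u)$. We normalize the bulk viscosity and the bending rigidity to one, and let $\mu\ge0$ be the surface viscosity. The bulk and surface stresses are
$$S=2e(u)-pI,\qquad \sigma=2\mu\, e_\Gamma(u)-qP .$$
The velocity $u\in\dot H^1(\mathbb R^3)\subset L^6$, the pressure $p\in L^2(\mathbb R^3)$ and the surface pressure $q$ solve
$$\operatorname{div}u=0\ \text{ in }\mathbb R^3,\qquad \operatorname{Div}u=0\ \text{ on }\Gamma,\tag{1}$$
$$\int_{\mathbb R^3}S:\nabla\phi+\int_\Gamma\sigma:\nabla_\Gamma\phi+\delta F(\phi)=0\quad\text{for all }\phi\in C_c^\infty(\mathbb R^3;\mathbb R^3).\tag{2}$$
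If $[\,\cdot\,]$ denotes the inner minus the outer trace, (2) says that
$$-\Delta u+\nabla p=f\,\mathcal H^2\llcorner\Gamma,\qquad f=[S]\nu=\operatorname{div}_\Gamma\sigma+(\sigma:A-G)\nu .\tag{3}$$

The surface $\Gamma_t$ moves with normal velocity $u\cdot\nu$. Its area and enclosed volume are conserved, and
$$\frac{d}{dt}F=-D,\qquad D=D_\mu(\Gamma):=\int_{\mathbb R^3}|\nabla u|^2+2\mu\int_\Gamma|e_\Gamma(u)|^2 .\tag{4}$$
This is the relaxational model of Lengeler [L1], posed in the whole space instead of a bounded container. The case $\mu=0$ is the usual inextensible vesicle model. Round spheres do not move, and we exclude them throughout.

### Previous results

Lengeler [L1] developed the linear theory with the analysis of singularities in mind. He observed that the energy is critical. He expected that blow-up could be excluded only by proving or assuming non-concentration of curvature, and he raised the problem of excluding self-contact.

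In a bounded container and for $\mu>0$, Köhne and Lengeler [KöL] proved local well-posedness. Lengeler [L2] then proved global existence and convergence for data close to a local minimizer. To my knowledge, this was the best global result for the model. Local well-posedness is also known for related models with inertia [CCS, WZZ, ALP] and for the planar problem [GKM].

For the Willmore flow, Kuwert and Schätzle [KS] proved global existence and convergence for spheres with $W\le8\pi$. Rupp [R] treated a variant with fixed isoperimetric ratio. These are $L^2$-gradient flows, with no fluid and no pointwise inextensibility constraint.

### New results

Let $\Gamma_j$ be surfaces and $B_j$ open balls of radii $R_j\to0$. We say that $\Gamma_j$ forms

* a **double point** if $\displaystyle\liminf_j\frac{|\Gamma_j\cap B_j|}{\pi R_j^2}\ge2$ and $\displaystyle\frac1{R_j}\int_{\Gamma_j\cap B_j}|H|\to0$;
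* a **collapsing handle** if every $\Gamma_j\cap B_j$ contains a one-holed torus.

The model examples of double points are two sheets coming into contact and a catenoidal neck closing.

**Theorem 1.** *Let $\mu=0$, and let $(\Gamma_t)_{0\le t<T}$ be the maximal smooth solution starting from any surface $\Gamma_0$. Exactly one of the following holds.*

1. *$T=\infty$, and $\Gamma_t$ converges smoothly to an embedded Helfrich surface.*
2. *For some $t_j\to T$, the sequence $\Gamma_{t_j}$ forms a double point or a collapsing handle.*

No smallness or non-concentration of curvature is assumed. In particular, a spherical vesicle can degenerate only through a double point.

**Theorem 2.** *Let $\Gamma_0$ have genus zero and satisfy*
$$\|H-C_0\|_{L^2(\Gamma_0)}+|C_0|\,|\Gamma_0|^{1/2}<\sqrt{32\pi}.\tag{5}$$
*There is $\mu_0=\mu_0(\Gamma_0,C_0)>0$ such that for $0\le\mu\le\mu_0$ the solution is smooth and embedded for all time and converges smoothly to a Helfrich surface.*

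For $C_0=0$, condition (5) is exactly $W(\Gamma_0)<8\pi$. Such data exist for every isoperimetric ratio [Sc]. By scaling, for $C_0=0$ and any given $\mu$, the theorem applies to all sufficiently large dilates of $\Gamma_0$.

**Theorem 3.** *Let $\Gamma_0$ be as in Theorem 2 and let $\mu>0$ be arbitrary. There are open sets $E_t$, $t\geq 0$, with $\partial E_0=\Gamma_0$, a divergence-free field $u\in L^2(0,\infty;\dot H^1)$, and a compact set $\mathcal T\subset(0,\infty)$ of upper box dimension at most $1/3$, with the following properties.*

1. *The map $t\mapsto 1_{E_t}\in L^1$ is $\frac12$-Hölder continuous, and $\partial_t1_{E_t}+\operatorname{div}(1_{E_t}u)=0$.*
2. *For every $t$, the set $\Gamma_t=\partial E_t$ is the image of a $W^{2,2}$ conformal embedding of $S^2$, with the initial area and enclosed volume.*
3. *Outside $\mathcal T$, $\Gamma_t$ is a smooth solution with velocity $u$. Moreover $F(\Gamma_t)+\int_s^tD\le F(\Gamma_s)$ for all $s<t$ outside $\mathcal T$.*
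4. *$\Gamma_t$ converges smoothly to a Helfrich surface as $t\to\infty$.*

I do not prove that $\mathcal T$ is empty for large $\mu$, or that this solution is unique after its first singular time. Contact with a container wall is not treated.

### Method

The proof rests on two estimates for the dissipation $D$. The first bounds the radius of a tubular neighbourhood of $\Gamma$ from below in terms of $D$. The second bounds $\dot D$ at that length scale. For $\mu=0$ they combine to give
$$\frac d{dt}\log\log(e+D)\le CD,$$
and the right side is integrable by (4).

The main obstacle is the nonlocal surface pressure $q$. We control it with a logarithmic loss, which this inequality can afford.

Blowing up to a Willmore surface and applying Bryant's classification is the idea of [KS]. Treating the dissipation as an elliptic datum on each time slice is in the spirit of [PR]. The count of singular times follows Leray [Le].

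## 2. Preliminaries

**Scaling.** *Rescaling by $\rho$* replaces $\Gamma$ by $\Gamma/\rho$ and
$$(u,p,q,t,\mu,C_0,D)\quad\text{by}\quad(\rho^2u,\ \rho^3p,\ \rho^2q,\ \rho^{-3}t,\ \mu/\rho,\ \rho C_0,\ \rho^3D).$$
It preserves the equations and $F$. We may therefore assume that $|\Gamma_0|=1$.

**Tame families.** A *family* $\mathcal K$ is a set of surfaces of fixed genus, area $1$, fixed enclosed volume $V<(36\pi)^{-1/2}$, and bounded $W$. On a family, $\int|A|^2$ is bounded by the Gauss–Bonnet theorem, and the diameter is bounded by [Si2].

A family is *tame* if no sequence in it forms a double point or a collapsing handle. In a tame family there is $\delta>0$ such that, for every ball $B$ of radius $R\le\delta$,
$$R^{-1}\int_{\Gamma\cap B}|H|\le\delta\quad\Longrightarrow\quad|\Gamma\cap B|\le(2-\delta)\pi R^2 .\tag{6}$$

Inserting $\phi(y)=y/\max(|y|,R)^2$ in $\int_\Gamma\operatorname{Div}\phi=-\int_\Gamma H\nu\cdot\phi$ and completing the square gives Simon's inequality [Si2]:
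$$\frac{|\Gamma\cap B_R|}{R^2}\le\frac W4+\frac1{2R}\int_{\Gamma\cap B_R}|H| .\tag{7}$$
By Cauchy–Schwarz, $|\Gamma\cap B_R|\le CR^2$ for all balls. Inequality (7) also shows that **a family of spheres with $\sup W<8\pi$ is tame.**

In Sections 3–6, $\mathcal K$ is a tame family. Constants there depend only on $\mathcal K$ and the unscaled $C_0$, and never on $\mu$.

**Local estimates.** The *reach* of $\Gamma$ is the largest radius for which all open balls tangent to $\Gamma$ are disjoint from $\Gamma$. Put $r(\Gamma)=\operatorname{reach}(\Gamma)/100$. Then $r\le1/100$ on $\mathcal K$.

Suppose the reach is at least $100$. Then $|A|\le1$, and each $\Gamma\cap B_{10}(x)$, $x\in\Gamma$, is a single graph over $T_x\Gamma$ with small slope and a universal $C^2$ bound. We compute local Sobolev norms in these charts, using fixed cutoffs. The subscript "ul" denotes the supremum of the local norms, on $\Gamma$ or in $\mathbb R^3$. Global norms are $\ell^2$-sums over covers with bounded overlap.

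The local trace, extension, Poincaré, Bogovskiĭ and Nečas inequalities hold with universal constants; see [Ga]. So does the interior estimate
$$\|\varphi\|_{H^{3/2}}\le C\big(\|\Delta_\Gamma\varphi\|_{H^{-1/2}}+\|\varphi\|_{L^2}\big),\tag{8}$$
with a larger disc on the right. It follows by interpolation between the $H^1$ and $H^2$ estimates for Lipschitz coefficients.

Let $d$ be the signed distance to $\Gamma$, positive outside. We fix the extension $m=\chi(d)\nabla d$ of $\nu$, where $\chi\in C_c^\infty(-1,1)$ equals $1$ near $0$. It satisfies $|m|+|\nabla m|\le C$.

The following local theory is proved in Section 8, independently of Sections 3–7.

**Proposition 4.** *Fix $\mu\ge0$ and $C_0$.*

*(a) For every non-round surface, (1)–(2) has a unique solution that is smooth up to $\Gamma$ from both sides. It depends smoothly on $\Gamma$. Every such surface starts a unique maximal smooth evolution.*

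*(b) Consider surfaces in a family with $r\ge r_0>0$ whose local graphs at scale $r_0$ are bounded in $H^{7/2}$. Their evolutions exist on a common interval $[0,\tau]$. They satisfy uniform $C^\infty$ bounds in space and time on $[\tau',\tau]$, for each $\tau'>0$.*

## 3. Three geometric lemmas

**Lemma 5.** *Let $\Gamma_j\in\mathcal K$ lie in a bounded set. A subsequence converges, in Hausdorff distance and as varifolds, to the image $\Gamma_\infty$ of a $W^{2,2}$ conformal embedding of a closed connected surface of no larger genus. The limit has density one at each of its points and area $1$. Its interior $E_\infty$ satisfies $1_{E_j}\to1_{E_\infty}$ in $L^1$.*

*Proof.* We use the compactness theorem of Chen and Li [CL, Theorem 1 and the description following it]. For immersions of fixed genus with bounded area and Willmore energy, it gives subsequential bubble-tree convergence with no loss of area. The limit consists of finitely many branched $W^{2,2}$ conformal immersions of closed surfaces, of no larger total genus. Their images form the Hausdorff limit, and the area measures converge.

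The density of the limit measure at a point is the number of preimages, counted with branching multiplicity [KuL, Theorem 3.1]. We show that it is less than $2$.

Let $\lambda$ be a weak limit of the measures $H_j^2\,\mathcal H^2\llcorner\Gamma_j$. Split $B_R(x)$ into $B_{\varepsilon R}(x)$ and an annulus. Cauchy–Schwarz and the area bound give
$$\limsup_j\frac1R\int_{\Gamma_j\cap B_R(x)}|H_j|\le C\varepsilon+C\lambda\big(\overline B_R(x)\setminus\{x\}\big)^{1/2}.$$
The right side is less than $\delta$ for small $\varepsilon$ and $R$. By (6), the density at $x$ is at most $2-\delta$.

The limiting immersions are therefore unbranched, injective and mutually disjoint. Their union is connected, so there is only one.

By Allard's compactness theorem [Si1], every varifold limit is integral, and hence determined by its area measure. Finally, the complement of $\Gamma_\infty$ has two components, by the Jordan–Brouwer theorem. Since $\Gamma_\infty$ is a null set and $V>0$, Hausdorff convergence gives $1_{E_j}\to1_{E_\infty}$. ∎

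**Lemma 6.** *For each $\Gamma\in\mathcal K$ there is a divergence-free $\phi\in C_c^\infty(\mathbb R^3;\mathbb R^3)$ with*
$$\int_\Gamma\operatorname{Div}\phi=1,\qquad\|\phi\|_{C^2}+\|\nabla\phi\|_{L^2}+|\delta F(\phi)|\le C .$$

*Proof.* The formula
$$\delta F(\phi)=\int_\Gamma(H-C_0)\big(\nu\cdot\Delta_\Gamma\phi-2A:e_\Gamma(\phi)\big)+\tfrac12(H-C_0)^2\operatorname{Div}\phi$$
gives $|\delta F(\phi)|\le C\|\phi\|_{C^2}$.

If the lemma fails, then after translations Lemma 5 yields a limit with $\int_{\Gamma_\infty}\operatorname{Div}\phi=0$ for all divergence-free test fields. By de Rham's theorem, the first variation of $\Gamma_\infty$ is the gradient of a distribution. This gradient is a finite measure supported on $\Gamma_\infty$. The distribution is thus a $BV_{\rm loc}$ function that is constant on both complementary components. Hence, for some constant $\kappa$,
$$\int_{\Gamma_\infty}\operatorname{Div}\phi=\kappa\int_{E_\infty}\operatorname{div}\phi\qquad\text{for all test fields }\phi .$$

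Since $|\nabla1_{E_\infty}|\le\mathcal H^2\llcorner\Gamma_\infty$, the mean curvature is bounded. The density is one everywhere, so $\Gamma_\infty$ is $C^{1,\alpha}$ by Allard's regularity theorem [Si1]. The displayed identity then makes it a smooth surface of constant mean curvature. By Alexandrov's theorem it is round. This contradicts $V<(36\pi)^{-1/2}$. ∎

**Lemma 7.** *Let $\Gamma$ be a surface with reach at least $100$ and $\int H^2\le\Lambda$. Every smooth function $\varphi$ on $\Gamma$ satisfies*
$$\operatorname{osc}\varphi\le C(\Lambda)\Big(\|\nabla\varphi\|_\infty+\sqrt{\log|\Gamma|}\,\|\nabla\varphi\|_2\Big).$$

*Proof.* The Michael–Simon inequality [Si1] states that $|U|^{1/2}\le C(|\partial U|+\int_U|H|)$ for $U\subset\Gamma$. So there is a universal $\varepsilon_0>0$ such that $|U|\le C|\partial U|^2$ whenever $\int_UH^2\le\varepsilon_0$.

Remove at most $\Lambda/\varepsilon_0+2$ points from the range of $\varphi$, so that each remaining interval $I$ is open and satisfies $\int_{\{\varphi\in I\}}H^2\le\varepsilon_0$. It suffices to bound each $|I|$.

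Put
$$\psi=\operatorname{dist}(\varphi,\mathbb R\setminus I),\qquad a(s)=|\{\psi>s\}|,\qquad s_1=|I|/2-\|\nabla\varphi\|_\infty .$$
We may assume that $s_1>0$. As $\Gamma$ is connected, $\max\psi=|I|/2$. For $0<s<s_1$ the set $\{\psi>s\}$ thus contains a geodesic unit disc, and $a(s)\ge1$.

For almost every such $s$, the coarea formula gives
$$a(s)\le C|\{\psi=s\}|^2\le C\,(-a'(s))\int_{\{\psi=s\}}|\nabla\psi| .$$
Divide by $a(s)$, take square roots and integrate over $(0,s_1)$. Cauchy–Schwarz yields $s_1\le C\sqrt{\log|\Gamma|}\,\|\nabla\varphi\|_2$. ∎

## 4. The bulk and surface pressures

For $\Gamma\in\mathcal K$ with dissipation $D$, define
$$\eta(\rho)^2=(\rho^3+\mu\rho^2)\,D\,\log(1/\rho).$$
This is nondecreasing on $(0,\frac12]$. After rescaling by $\rho$, it reads $\eta^2=(1+\mu)D\log(1/\rho)$.

**Proposition 8.** *Let $\Gamma\in\mathcal K$, $0<\rho\le r(\Gamma)$ and $\eta=\eta(\rho)$. After rescaling by $\rho$, there are constants $p_0,q_0$ with*
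$$\|p-p_01_E\|_{L^2_{\rm ul}}+\|q-q_0\|_{L^2_{\rm ul}}+\|G-p_0+q_0H\|_{H^{-1/2}_{\rm ul}}\le C\eta,\tag{9}$$
$$|p_0|+|q_0|\le C(\eta+\rho^2).\tag{10}$$
*If $\eta\le1$, then $S$ and $\sigma$ are bounded in $L^2_{\rm ul}$, $H$ is bounded in $H^{3/2}_{\rm ul}$, and the local graphs are bounded in $H^{7/2}$.*

*Proof.* We work in rescaled variables. The reach is at least $100$, $|\Gamma|=\rho^{-2}$, and $|C_0|\le C\rho$. For $x\in\Gamma$ set
$$\beta(x)=\|\nabla u\|_{L^2(B_5(x))}+\mu\|e_\Gamma(u)\|_{L^2(\Gamma\cap B_5(x))}.$$
By Fubini's theorem, $\|\beta\|_\infty^2+\|\beta\|_{L^2(\Gamma)}^2\le C(1+\mu)D$. Lemma 7 therefore gives
$$|\nabla\varphi|\le C\beta\ \text{ on }\Gamma\quad\Longrightarrow\quad\operatorname{osc}\varphi\le C\eta .\tag{11}$$

On the two components $U^\pm$ of $B_5(x)\setminus\Gamma$ we have $\nabla p=\Delta u$. By Nečas' inequality there are constants $c^\pm(x)$ with
$$\|p-c^\pm(x)\|_{L^2(U^\pm)}\le C\beta(x).\tag{12}$$

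*Step 1: oscillation of $q$.* Let $q_x$ be the mean of $q$ on $\Gamma\cap B_2(x)$. Bogovskiĭ's construction in the graph chart gives a tangent field $v\in H^1_0(\Gamma\cap B_2(x))$ with
$$\operatorname{div}_\Gamma v=q-q_x,\qquad\|v\|_{H^1}\le C\|q-q_x\|_2 .$$
Extend $v$ to $\phi\in H^1_0(B_5(x))$ with the same bound. By density we may use $\phi$ in (2).

Since $\phi\cdot\nu=0$ on $\Gamma$, the term $\delta F(\phi)$ vanishes and the constants $c^\pm$ do not contribute. Hence
$$\|q-q_x\|_{L^2(\Gamma\cap B_2(x))}\le C\beta(x).$$

Let $\vartheta\ge0$ be a smooth bump function supported in $B_2$ and equal to $1$ on $B_1$. Put
$$\bar q(x)=\frac{\int_\Gamma\vartheta(x-y)q(y)\,dy}{\int_\Gamma\vartheta(x-y)\,dy}.$$
Then $|\bar q(x)-q_x|+|\nabla\bar q(x)|\le C\beta(x)$. By (11), $\|q-q_0\|_{L^2_{\rm ul}}\le C\eta$ for a constant $q_0$.

*Step 2: the constant $q_0$.* Test (2) with $\phi_\rho(y)=\phi(\rho y)/\rho$, where $\phi$ comes from Lemma 6. This field is divergence-free, and
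$$\int_\Gamma\operatorname{Div}\phi_\rho=\rho^{-2},\qquad\|\nabla\phi_\rho\|_\infty+|\delta F(\phi_\rho)|\le C,\qquad\|\nabla\phi_\rho\|_2\le C\rho^{-3/2}.$$
The surface is covered by $C\rho^{-2}$ unit balls. Therefore
$$|q_0|\rho^{-2}\le C\big(\eta\rho^{-2}+\sqrt D\,\rho^{-3/2}+1\big),$$
which is (10) for $q_0$.

*Step 3: the bulk pressure.* The function $p$ is harmonic off $\Gamma$. Put $p^\pm(x)=p(x\pm\nu(x))$. Interior estimates and (12) give $|p^\pm-c^\pm|+|\nabla p^\pm|\le C\beta$. By (11), $\operatorname{osc}p^\pm\le C\eta$.

The function $p^+$ vanishes somewhere. Otherwise the maximum principle would give $|p(y)|\ge c/|y-y_0|$ on $\{d\ge1\}$, for some $y_0\in E$ and $c>0$. But (3) implies $p(y)=O(|y|^{-2})$.

Now apply the maximum principle on $\{d\ge1\}$ and on $\{d\le-1\}$, and use (12) near $\Gamma$. This gives $\|p-p_01_E\|_{L^2_{\rm ul}}\le C\eta$ for a constant $p_0$.

To bound $p_0$, test (2) with $m$. We have $\int_E\operatorname{div}m=\rho^{-2}$ and
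$$|\delta F(m)|=\Big|\int_\Gamma G\Big|\le C\int_\Gamma(|A|^2+C_0^2)\le C .$$
The remaining terms are $O((\eta+\rho^2)\rho^{-2})$. This proves (10).

*Step 4: the normal equation.* Let $w\in H^{1/2}(\Gamma)$ be supported in one chart. Test (2) with a local $H^1$ extension of $w\nu$. Since $\sigma:\nabla_\Gamma(w\nu)=-w\,\sigma:A$, we obtain
$$\Big|\int_\Gamma(G-p_0+q_0H)w\Big|\le C\eta\|w\|_{H^{1/2}} .$$
This completes the proof of (9).

If $\eta\le1$, then $\Delta_\Gamma H$ is bounded in $H^{-1/2}_{\rm ul}$. By (8), $H$ is bounded in $H^{3/2}_{\rm ul}$. Interior estimates for the prescribed mean curvature equation then bound the graphs successively in $C^{2,1/2}$, $W^{3,4}$ and $H^{7/2}$. ∎

## 5. The dissipation controls the reach

We use two known theorems on Willmore surfaces in $\mathbb R^3$.

* **Removability** [KS, Lemma 4.1]. Let $\Sigma$ be a noncompact, properly embedded Willmore surface with $\int|A|^2<\infty$ and $\liminf_{R\to\infty}|\Sigma\cap B_R|/(\pi R^2)<2$. Invert $\Sigma$ about a point not on it, and add the image of infinity. The result is a smooth closed Willmore surface.
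* **Classification** [Br]. An embedded Willmore sphere is round.

**Proposition 9.** *There is $c_1\in(0,\frac12)$ such that $r(\Gamma)+\eta(r(\Gamma))\ge c_1$ for all $\Gamma\in\mathcal K$ and all $\mu\ge0$.*

*Proof.* Otherwise there are $\Gamma_j$ and $\mu_j$ with $r_j\to0$ and $\eta(r_j)\to0$. The rescaled surfaces $\Sigma_j=\Gamma_j/r_j$ have reach exactly $100$. After a translation, $0\in\Sigma_j$, and an open ball of radius $200$ tangent to $\Sigma_j$ at $0$ meets $\Sigma_j$.

By the reach bound and Proposition 8, a subsequence converges in $C^2_{\rm loc}$, with multiplicity one, to a properly embedded $\Sigma$. The local graphs also converge weakly in $H^{7/2}$. By (9) and (10), $G_j\to0$ in distributions. The rescaled spontaneous curvatures tend to zero. Hence
$$\Delta_\Sigma H+H\big(|A|^2-\tfrac12H^2\big)=0 .$$
Elliptic regularity makes $\Sigma$ a smooth Willmore surface, and $\int_\Sigma|A|^2<\infty$. It has no compact component, because $\Sigma_j$ is connected and $|\Sigma_j|\to\infty$.

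For every $\varepsilon>0$, the area bound gives
$$R^{-1}\int_{\Sigma\cap B_R}|H|\le C\varepsilon+C\|H\|_{L^2(\Sigma\setminus B_{\varepsilon R})}.$$
So the left side tends to zero as $R\to\infty$. For fixed large $R$ we may thus apply (6) to $\Gamma_j$ at radius $Rr_j$. In the limit we find
$$|\Sigma\cap B_R|\le(2-\delta)\pi R^2\qquad\text{for all large }R.\tag{13}$$

By removability, each component of $\Sigma$ inverts to a closed embedded Willmore surface. Its genus is zero, since otherwise $\Gamma_j$ would form a collapsing handle. By the classification, each component of $\Sigma$ is a plane. By (13) there is only one.

Thus $\Sigma_j\cap B_{500}$ is a single graph over $T_0\Sigma_j$ that tends to zero in $C^2$. For large $j$ it misses both open tangent balls of radius $200$ at $0$. This is a contradiction. ∎

## 6. Growth of the dissipation

**Proposition 10.** *Suppose that at some time a smooth solution lies in $\mathcal K$. Let $\rho\le r(\Gamma)$ satisfy $\eta(\rho)\le1$. Then $\dot D\le C\rho^{-3}D$ at that time.*

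*Proof.* Rescale by $\rho$. We must show that $\dot D\le CD$, uniformly in the rescaled viscosity $\mu\in[0,\infty)$.

Let $b$ be the tangent field with components $b_i=\nu\cdot\nabla_iu$. Put
$$n=\|\nabla u\|_{L^2(\mathbb R^3)},\qquad N=\|\nabla u\|_{H^1(\mathbb R^3\setminus\Gamma)} .$$
Then $n\le\min(N,\sqrt D)$. The trace inequality gives $\|\nabla_\Gamma u\|_{L^2(\Gamma)}^2\le CnN$. Since $u$ is the single layer potential of a smooth force, all integrals below converge and may be differentiated in time.

*Step 1: differentiating the equation.* The flow of $u$ is bi-Lipschitz and smooth on each side of $\Gamma$. It preserves both the volume element and the area element. In (2), take the test field that equals the present $u$ and is constant along particle paths. We differentiate in time, and write a dot for the material derivative.

Since $(\nabla\phi)^\cdot=-\nabla\phi\,\nabla u$ and $\operatorname{div}u=0$, the bulk term gives
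$$\frac d{dt}\int|e(u)|^2-\int S:(\nabla u\,\nabla u).$$

In a convected parametrization $X$, the surface integrand is $\sigma^{ij}\partial_iX\cdot\partial_j\phi$. With $e=e_\Gamma(u)$, its derivative is $\dot\sigma^{ij}e_{ij}+\sigma^{ij}\partial_iu\cdot\partial_ju$. We have $\dot g_{ij}=2e_{ij}$. Also $\operatorname{tr}e=0$, and hence $\operatorname{tr}e^3=0$. It follows that
$$\dot\sigma^{ij}e_{ij}=\mu\,(|e|^2)^\cdot+2q|e|^2 .$$

The term $\delta F(\phi)$ gives $F'':=\frac{d^2}{ds^2}\big|_{0}F(X+su)$. Since $|q|\le|\sigma|$, we obtain
$$\tfrac12\dot D+F''\le C\int_{\mathbb R^3}|S||\nabla u|^2+C\int_\Gamma|\sigma||\nabla_\Gamma u|^2 .\tag{14}$$

*Step 2: the second variation.* The mean curvature of $X+su$ is
$$H_s=g_s^{ij}\,\nu_s\cdot(A_{ij}\nu+s\nabla^2_{ij}u).$$
Here $g_s$, $\nu_s$ and the area element are smooth functions of $s\nabla_\Gamma u$, and $\nu'=-b$. Moreover $\nabla_ib_j=\nu\cdot\nabla^2_{ij}u+O(|\nabla_\Gamma u|)$. Hence
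$$H'=\operatorname{div}_\Gamma b+O(|\nabla_\Gamma u|),\qquad H''=-2b\cdot\Delta_\Gamma u+O\big(|\nabla b||\nabla_\Gamma u|+|\nabla_\Gamma u|^2\big).$$

By symmetry of the Hessian, $\operatorname{curl}b=O(|\nabla_\Gamma u|)$. Bochner's formula then gives
$$\|\nabla b\|_2^2\le\|\operatorname{div}_\Gamma b\|_2^2+C\|\nabla_\Gamma u\|_2^2 .$$
Integrate the term $(H-C_0)\,b\cdot\Delta_\Gamma u$ by parts once, and use Young's inequality. The result is
$$F''\ge\tfrac12\|\nabla b\|_2^2-C\int_\Gamma(1+|\nabla H|)|\nabla_\Gamma u|^2 .$$

By Proposition 8, $S$, $\sigma$ and $\nabla H$ are bounded in $L^2_{\rm ul}$. On each side of $\Gamma$, the space $H^1$ embeds locally in $L^4$ and has traces in $L^4(\Gamma)$. Apply Hölder's inequality on balls of unit size and sum. Then (14) becomes
$$\dot D+\|\nabla b\|_2^2\le CN^2 .\tag{15}$$

It remains to prove that, for each $\varepsilon>0$,
$$N^2\le\varepsilon\|\nabla b\|_2^2+C_\varepsilon n^2.\tag{16}$$

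*Step 3: the normal vorticity.* Let $\Omega=\operatorname{curl}u$, and let $\omega=\nu\cdot\Omega$ on $\Gamma$. In an oriented orthonormal frame $\tau_1,\tau_2$ put $B_{ij}=\nabla_iu\cdot\tau_j$. The symmetric part of $B$ is $e_\Gamma(u)$, and $B_{12}-B_{21}=\omega$.

We have $\nabla_kB_{ij}=\nabla^2_{ki}u\cdot\tau_j+A_{kj}b_i$. Since the Hessian is symmetric and $\operatorname{tr}B=0$,
$$\nabla_iB_{ji}=O(|b|),\qquad\nabla_iB_{ij}=\Delta_\Gamma u\cdot\tau_j+O(|b|).$$
Adding and subtracting these identities gives
$$2\operatorname{div}_\Gamma e_\Gamma(u)=\nu\times\nabla\omega+O(|b|),\qquad\Delta_\Gamma u=\nu\operatorname{div}_\Gamma b+\nu\times\nabla\omega+O(|\nabla_\Gamma u|).\tag{17}$$

The field $u$ is continuous and divergence-free, so $[\nabla u]=a\otimes\nu$ with $a$ tangential. By (3), $a=Pf$. Thus $[\Omega]=\nu\times f$. In particular $\zeta=m\cdot\Omega$ is continuous across $\Gamma$, with trace $\omega$.

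Off $\Gamma$, the field $\Omega$ is harmonic and divergence-free. Green's formula gives
$$\int_{\mathbb R^3\setminus\Gamma}\nabla\Omega:\nabla(\zeta m)=\int_\Gamma\omega\,\nu\cdot[\partial_\nu\Omega]=-\int_\Gamma\omega\operatorname{Div}[\Omega]=-\int_\Gamma f\cdot(\nu\times\nabla\omega).$$
The left side is at least $\|\nabla\zeta\|_2^2-CnN$.

On the right, (3) and (17) give $Pf=-\nabla q+\mu\,\nu\times\nabla\omega+O(\mu|b|)$. The term containing $q$ integrates to zero. Therefore
$$\|\nabla\zeta\|_{L^2(\mathbb R^3)}^2+\tfrac\mu2\|\nabla\omega\|_{L^2(\Gamma)}^2\le C(1+\mu)\,nN .$$
If $\mu\le1$, use the first term and the trace theorem. If $\mu\ge1$, use the second term and divide by $\mu$. In both cases
$$\|\omega\|_{H^{1/2}(\Gamma)}^2\le CnN .\tag{18}$$

*Step 4: bulk regularity.* The local Dirichlet estimate for the Stokes system near a $C^2$ boundary [Ga, Section IV.5] gives, for $x\in\Gamma$,
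$$\|\nabla^2u\|_{L^2(B_1(x)\setminus\Gamma)}\le C\Big(\|\nabla u\|_{L^2(B_2(x))}+\inf_{c\in\mathbb R^3}\|u-c\|_{H^{3/2}(\Gamma\cap B_2(x))}\Big).$$
Here the lower-order terms have been removed by the Poincaré and Nečas inequalities.

Estimate the last term by (8) and (17), noting that Lipschitz functions are multipliers on $H^{-1/2}$. Sum over a cover of $\Gamma$, and add the interior Stokes estimates. With (18) and interpolation we get
$$N^2\le C\big(nN+\|b\|_{H^{1/2}}^2+\|\omega\|_{H^{1/2}}^2\big)\le C\big(nN+\sqrt{nN}\,\|\nabla b\|_2\big).$$
Young's inequality gives (16). Together with (15), this proves the proposition. ∎

**Corollary 11.** *Put $\ell=\log(e+(1+\mu)D)$. Along any smooth solution in $\mathcal K$,*
$$r^{-3}\le CQ,\qquad\dot D\le CQD,\qquad\text{where }Q=1+D\ell+(\mu D\ell)^{3/2}.\tag{19}$$

*Proof.* Let $\rho\in(0,\frac12)$ solve $\rho+\eta(\rho)=c_1$. Proposition 9 gives $\rho\le r$, so Proposition 10 applies. It suffices to show that $\rho^{-3}\le CQ$.

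This is clear if $\rho\ge c_1/2$. Otherwise
$$c_1^2/4\le(\rho^3+\mu\rho^2)D\log(1/\rho)\le(1+\mu)D\rho .$$
The outer inequality gives $\log(1/\rho)\le C\ell$. The first one then gives $\rho^{-3}\le CD\ell$ or $\rho^{-2}\le C\mu D\ell$. ∎

## 7. Proofs of the theorems

The area bound $|\Gamma\cap B_R|\le CR^2$ implies the trace inequality $\int_\Gamma|\varphi|\le C\|\nabla\varphi\|_{L^1(\mathbb R^3)}$ [MZ]. Applying it to $|u|^4$ and using Sobolev's inequality gives
$$\|u\|_{L^4(\Gamma)}\le C\sqrt D .\tag{20}$$

**Lemma 12.** *If a maximal smooth solution stays in a tame family and has bounded $D$, then it is global and converges smoothly to a Helfrich surface.*

*Proof.* Here constants may depend on $\mu$ and $\sup D$. By (19) the reach is bounded below. Proposition 8, applied at a fixed small scale, bounds the local graphs in $H^{7/2}$. By Proposition 4(b) the solution is global and satisfies uniform $C^\infty$ bounds.

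By (4) there are $t_j\to\infty$ with $D(t_j)\to0$. Along a subsequence, suitable translates $\Gamma_{t_j}-x_j$ converge smoothly to a surface $\Sigma$. By (9) and (10), $\Sigma$ is a Helfrich surface. Also $F(\Gamma_t)\downarrow F(\Sigma)$. We may assume that $F(\Gamma_t)>F(\Sigma)$ for all $t$, since otherwise the solution is eventually stationary.

We use Lengeler's Łojasiewicz–Simon inequality [L2, Section 1]. There is $\theta\in(0,\frac12]$ such that every $\Gamma$ that is $H^{7/2}$-close to $\Sigma$, with the same area and volume, satisfies
$$|F(\Gamma)-F(\Sigma)|^{1-\theta}\le C\sup\Big\{\int_\Gamma Gw:\ \|w\|_{H^{1/2}}\le1,\ \int_\Gamma w=\int_\Gamma Hw=0\Big\}.$$
By (9), the right side is at most $C\sqrt D$ along our solution.

Fix a small $\varepsilon>0$. For $t\ge t_j$, as long as $\Gamma_t-x_j$ is a normal graph $h(t)$ over $\Sigma$ with $\|h\|_{C^4}\le\varepsilon$, (4) and (20) give
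$$-\frac d{dt}\big(F(\Gamma_t)-F(\Sigma)\big)^\theta\ge c\sqrt D\ge c\|\partial_th\|_{L^2}.$$
So $\|h(t)\|_{L^2}$ is arbitrarily small on this interval when $j$ is large. Interpolation with the uniform higher bounds gives $\|h\|_{C^4}\le\varepsilon/2$.

The graph representation therefore persists for all time, and $\partial_th\in L^1(t_j,\infty;L^2)$. Hence $h(t)$ converges in $L^2$ and, by interpolation, in $C^\infty$. The limit is a translate of $\Sigma$. ∎

**Proof of Theorem 1.** Smooth convergence keeps the reach bounded below, so the two alternatives are incompatible.

Suppose the second alternative fails. Then the orbit is a tame family, because the reach is bounded below on compact time intervals. For $\mu=0$, (19) gives $\dot\ell\le CD\ell$. By (4),
$$\ell(t)\le\ell(0)\,e^{CF(\Gamma_0)}.\tag{21}$$
Thus $D$ is bounded, and Lemma 12 applies. ∎

**Proof of Theorem 2.** Let $\mathcal K$ consist of all genus-zero surfaces with the area and volume of $\Gamma_0$ and with $F\le F(\Gamma_0)$. By (5) and the triangle inequality, $\sup_{\mathcal K}W<8\pi$. So $\mathcal K$ is tame. It is invariant under the evolution for every $\mu$.

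On a fixed surface, let $u_\mu$ be the velocity for viscosity $\mu$. Testing the equations for $u_\mu$ and for $u_0$ with $u_\mu$ gives
$$D_\mu=-\delta F(u_\mu)=\int\nabla u_0:\nabla u_\mu\le\sqrt{D_0D_\mu}.$$
Hence
$$D_\mu\le D_0 .\tag{22}$$

Let $\mu\le1$. As long as $\mu^3D\ell\le1$, we have $Q\le1+2D\ell$, and (21) holds with a constant independent of $\mu$. During that time,
$$\ell\le L:=\log\big(e+2D_0(\Gamma_0)\big)\,e^{CF(\Gamma_0)},\qquad D\le e^L .$$
Choose $\mu_0\le1$ with $\mu_0^3Le^L<1$. For $\mu\le\mu_0$ the condition $\mu^3D\ell<1$ holds initially, and it persists by continuity. Lemma 12 applies. ∎

**Proof of Theorem 3.** Keep the family $\mathcal K$ from the previous proof, and fix $\mu>0$. By (19), for each $\alpha>3/2$ there is $C_\alpha$ such that
$$(1+D_\mu)^{-\alpha}+C_\alpha t\quad\text{is nondecreasing along smooth $\mu$-solutions in }\mathcal K.\tag{23}$$

*Approximation.* Let $n>D_\mu(\Gamma_0)$ be an integer. Run the flow with viscosity $\mu$ until $D_\mu=2n$, or forever if that never happens. By Lemma 12 it cannot break down earlier.

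At that moment $D_0\ge2n$, by (22). Switch to the flow with viscosity $0$, which is global by Theorem 2. Run it until $D_0=n$; this happens in finite time by (4). Now $D_\mu\le n$. Switch back and repeat.

By (23), each $\mu$-phase lasts at least a time $c(n)>0$. We thus obtain a piecewise smooth evolution $\Gamma^n_t=\partial E^n_t\in\mathcal K$ for all $t\ge0$. Its dissipation $D^n$, taken right-continuous, satisfies $\int_0^\infty D^n\le F(\Gamma_0)$.

*Compactness.* By (20),
$$|E^n_t\,\triangle\, E^n_s|\le C\int_s^t\sqrt{D^n}\le C|t-s|^{1/2}.$$
The sets have fixed volume and bounded diameter, so they remain in a bounded region on bounded time intervals. They also have perimeter $1$.

Along a subsequence, $1_{E^n_t}$ therefore converges in $L^1$, locally uniformly in $t$, and the velocities converge weakly in $L^2(0,\infty;\dot H^1)$. The transport equation passes to the limit, which proves assertion 1. Lemma 5, applied at each time, proves assertion 2.

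*Regular times.* Put $z_n=\min(D^n,n)$. This function equals $n$ during the $0$-phases, and it can only jump downwards. So $(1+z_n)^{-\alpha}+C_\alpha t$ is nondecreasing on all of $[0,\infty)$. By Helly's theorem we may assume that $z_n\to z\in[0,\infty]$ pointwise. By Fatou's lemma, $\int_0^\infty z\le F(\Gamma_0)$.

Let $O$ be the open set of times $t>0$ that have a neighbourhood on which the $z_n$ are uniformly bounded. Put $\mathcal T=(0,\infty)\setminus O$.

Near a point of $O$, and for large $n$, the approximations are $\mu$-solutions with bounded dissipation. By (19) and Propositions 8 and 4(b), they converge smoothly to a $\mu$-solution. Near $t=0$ they coincide with the local smooth solution. The energy inequality follows from Fatou's lemma once we know that $\mathcal T$ is a null set.

*Singular times.* If $t\in\mathcal T$ and $0\le s<t$, then
$$(1+z(s))^{-\alpha}\le C_\alpha(t-s).$$
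Otherwise monotonicity would bound the $z_n$ near $t$. Taking $s=0$ shows that $\mathcal T$ stays away from $0$. For all sufficiently small $\tau$ we also obtain
$$\int_{t-\tau}^tz\ge c\,\tau^{1-1/\alpha}\qquad\text{for every }t\in\mathcal T .$$
A $\tau$-separated subset of $\mathcal T$ therefore has at most $C\tau^{-(1-1/\alpha)}$ points. Thus $\mathcal T$ is compact. Letting $\alpha\downarrow3/2$ shows that its upper box dimension is at most $1/3$. This completes assertion 3.

*Convergence.* After the last singular time, the limit is a smooth solution in $\mathcal K$ with integrable $D$. Every sufficiently late interval of length $2^{-\alpha-1}/C_\alpha$ contains a time at which $D\le1$. By (23), $(1+D)^{-\alpha}\ge2^{-\alpha-1}$ for all large $t$. Lemma 12 gives assertion 4. ∎

## 8. Proof of Proposition 4

The local theorem of [KöL] assumes a bounded container, $\mu>0$, and more regularity than $H^{7/2}$. We verify the hypotheses of quasilinear parabolic theory in our setting.

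Fix a smooth reference surface $\Sigma$ and an integer $k\ge1$. Put
$$X_0=H^{k+1/2}(\Sigma),\qquad X_1=H^{k+7/2}(\Sigma),\qquad Y=(X_0,X_1)_{7/12,\,12/5}=B^{k+9/4}_{2,12/5}(\Sigma).$$
The space $Y$ is the trace space for maximal $L^{12/5}$-regularity. It embeds in $H^{k+17/8}\subset C^{k+1}$, and smooth functions are dense in it. For $k=1$, the embedding $H^{7/2}\subset Y$ is compact.

Let $X:\Sigma\to\mathbb R^3$ be an embedding of class $Y$ with non-round image $\Gamma$.

*Step 1: the single layer operator.* Let $\mathcal S_Xf$ be the trace on $\Gamma$ of the Stokes flow generated by the force $f\,\mathcal H^2\llcorner\Gamma$, with both pulled back to $\Sigma$. We claim that $\mathcal S_X:H^{k-1/2}\to H^{k+1/2}$ is bounded and depends smoothly on $X\in C^{k+1}$.

Put $Z=H^k(\mathbb R^3\setminus\Gamma)$. Regularity for the Laplace transmission problem across a $C^{k+1}$ interface shows that $\nabla\Delta^{-1}\operatorname{div}$ is bounded on $Z$. It also shows that $f\mapsto\nabla\Delta^{-1}(f\,\mathcal H^2\llcorner\Gamma)$ is bounded from $H^{k-1/2}$ to $Z$. So the force is the divergence of a field in $Z$.

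The system $-\Delta u+\nabla p=\operatorname{div}\Psi$, $\operatorname{div}u=\psi$ is solved by
$$p=\psi+\Delta^{-1}\operatorname{div}\operatorname{div}\Psi,\qquad\nabla u=\nabla\Delta^{-1}(\nabla p-\operatorname{div}\Psi).$$
Hence $(\Psi,\psi)\mapsto(\nabla u,p)$ is bounded on $Z$.

Nearby embeddings are obtained from $X$ by compactly supported $C^{k+1}$ diffeomorphisms that depend affinely on the embedding. Pulling back perturbs this system by coefficients that are small in $C^k$. A Neumann series proves the claim.

For smooth $X$, the operator $\mathcal S_X$ is a symmetric pseudodifferential operator. Integrating the Stokes multiplier over the normal frequency gives its principal symbol
$$s(\xi)=\frac1{4|\xi|}\operatorname{diag}(1,2,1)\qquad\text{in the frame }(\xi,\ \nu\times\xi,\ \nu).$$

*Step 2: the stationary system.* As in [L1], we separate tangential and normal parts and write $U=dX\,v+w\nu$. With $\sigma=2\mu e_\Gamma(U)-qP$, define
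$$\mathcal L_X(v,w,q,f)=\Big((dX)^{-1}(Pf-\operatorname{div}_\Gamma\sigma),\ \ f\cdot\nu-\sigma:A,\ \ -\operatorname{Div}U,\ \ U-\mathcal S_Xf\Big).$$
Let $(i,j)=(k+1,k)$ if $\mu>0$, and $(i,j)=(k+\frac12,k+\frac12)$ if $\mu=0$.

The tensor $e_\Gamma(U)$ is the symmetric covariant gradient of $v$ minus $wA$, and $A\in H^{k+1/8}$. By Sobolev multiplication,
$$\mathcal L_X:H^i\times H^{k+1/2}\times H^j\times H^{k-1/2}\to H^{j-1}\times H^{k-1/2}\times H^{i-1}\times H^{k+1/2}$$
is bounded and smooth in $X\in Y$.

For smooth $X$, identify $v$ with $dX\,v$. The principal symbol relative to these spaces is
$$\begin{aligned}&\big(Pf+\mathrm i\xi q,\ \ f\cdot\nu,\ \ -\mathrm i\xi\cdot v,\ \ v+w\nu-s(\xi)f\big)&&\text{if }\mu=0,\\&\big(\mu|\xi|^2v+\mu\xi(\xi\cdot v)+\mathrm i\xi q,\ \ f\cdot\nu,\ \ -\mathrm i\xi\cdot v,\ \ w\nu-s(\xi)f\big)&&\text{if }\mu>0.\end{aligned}$$
Both are invertible, as one sees in the frame above. The operator $\mathcal L_X$ is also formally symmetric. It is therefore Fredholm of index zero.

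To pass to $X\in Y$ we use the following fact [Se]. The norm modulo compact operators of a classical pseudodifferential operator of order zero on $L^2$ equals the supremum norm of its principal symbol. We reduce to order zero with powers of $1-\Delta_\Sigma$.

Let smooth embeddings $X_n$ converge to $X$ in $Y$. The symbols depend only on $dX_n$, so the inverses of $\mathcal L_{X_n}$ modulo compact operators are uniformly bounded. The norm limit $\mathcal L_X$ is thus Fredholm, and its index is zero by continuity.

For an element of the kernel, the energy identity shows that the Stokes flow generated by $f$ has zero velocity. Thus $U=0$ and $f=c\nu$ for a constant $c$. The first two equations give $\nabla q=0$ and $c+qH=0$. By Alexandrov's theorem $H$ is not constant, so $q=c=0$. Hence $\mathcal L_X$ is an isomorphism.

Since $k$ is arbitrary, solving with data $(0,-G,0,0)$ proves the stationary part of (a).

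Let $\mathcal M_X:H^{k-1/2}\to H^{k+1/2}$ send $\gamma$ to the $w$-component of $\mathcal L_X^{-1}(0,\gamma,0,0)$. It is smooth in $X$. For smooth $X$, its principal symbol is $1/(4|\xi|)$.

*Step 3: the evolution.* Take $X=\mathrm{id}+h\nu_\Sigma$. Let $\mathcal U\subset Y$ be the open set of $h$ such that $|h|<\operatorname{reach}\Sigma$, the graph is non-round, and its metric $g$ satisfies
$$\big|\,|\xi|_g^3/|\xi|_\Sigma^3-1\big|<\tfrac14\qquad\text{for all }\xi\ne0.$$
Every non-round surface of class $Y$ is such a graph over a suitable smooth $\Sigma$.

The expression $G$ is affine in the third and fourth derivatives of $h$. Its coefficients are smooth functions of $(x,h,\nabla h,\nabla^2h)$, and so are multipliers on $H^{k-1/2}$. The evolution equation $\partial_th=-(\nu\cdot\nu_\Sigma)^{-1}\mathcal M_XG$ therefore has the form
$$\partial_th+\mathcal A(h)h=\mathcal B(h),$$
with smooth maps $\mathcal A:\mathcal U\to\mathcal L(X_1,X_0)$ and $\mathcal B:\mathcal U\to X_0$.

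For smooth $h$, the principal symbol of $\mathcal A(h)$ is $|\xi|_g^3/4$. By the essential norm formula and continuity, for every $h\in\mathcal U$ we can write
$$\mathcal A(h)=\tfrac14(I+R+K)(1-\Delta_\Sigma)^{3/2},$$
where $\|R\|\le\frac12$ and $K$ is compact on $X_0$.

A Neumann series on $\operatorname{Re}\lambda\ge0$ handles the perturbation $R$ in the resolvent. The term containing $K$ has relative bound zero. So $-\mathcal A(h)$ generates an analytic semigroup on the Hilbert space $X_0$, and consequently $\mathcal A(h)$ has maximal $L^{12/5}$-regularity.

The quasilinear existence theorem [PS, Theorem 5.1.1] now gives a unique solution
$$h\in W^{1,12/5}(0,\tau;X_0)\cap L^{12/5}(0,\tau;X_1),$$
with $\tau$ locally uniform in $h(0)\in\mathcal U$.

*Step 4: smoothness.* We use Angenent's parameter trick; see [An] and [PS, Sections 5.2 and 9.4]. Let $Z_a$ be finitely many smooth vector fields spanning $T\Sigma$, and let $\psi_\lambda$ be the time-one flow of $\sum\lambda_aZ_a$.

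The function $h((1+\theta)t,\psi_{t\lambda}(x))$ solves the equation for the embedding $\psi_{t\lambda}+h\,\nu_\Sigma\circ\psi_{t\lambda}$, with a factor $1+\theta$ and the additional term $\sum\lambda_aZ_ah$. By Steps 1 and 2, this equation depends smoothly on $(\lambda,\theta)$.

The implicit function theorem in the maximal regularity space gives smooth dependence of the solution on $(\lambda,\theta,h(0))$. Hence $h$ is smooth for $t>0$, and it depends continuously on $h(0)$ in $C^\infty_{\rm loc}((0,\tau)\times\Sigma)$. For smooth data we may take $k$ arbitrarily large, which gives smoothness up to $t=0$. This proves (a).

For (b), take $k=1$. Modulo translations, the given surfaces are relatively compact in the topology of $Y$. Their limits are embedded, by the reach bound, and non-round, since area and volume are fixed. Finitely many of the neighbourhoods from Steps 3 and 4 cover the closure. This gives the common existence time and the uniform bounds. ∎
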